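\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Tm}{\mathbb{T}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Un}{\mathbf{U}}
\newcommand{\Sym}{\mathbf{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\begin{document}

\begin{center}
{\huge\bf Elliptic closed orbits for generic interactions.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
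\end{center}

\vspace{.8cm}
\textit{R\'esum\'e :}
Pour une interaction lisse g\'en\'erique de courte port\'ee, un gaz de particules sur une vari\'et\'e de courbure n\'egative poss\`ede des tores KAM \`a une \'energie positive prescrite. Il n'est donc pas ergodique.

\textit{Abstract :}
For an open and dense set of smooth short range interactions, a gas of $N\geq 2$ particles on a negatively curved manifold has a totally elliptic closed orbit, surrounded by KAM tori, at a prescribed positive energy. The ergodic hypothesis is thus generically false for these systems, up to a positive density and however weak the interaction, although each free particle is Anosov.

\vspace{.8cm}

Bernard \cite{B}, completing \cite{O08,RR}, proved that a generic potential makes all the closed orbits of a convex Hamiltonian non-degenerate on a prescribed energy level. The next question is whether one of these orbits is elliptic. It bears on Boltzmann's ergodic hypothesis, because KAM theory rules out ergodicity near a generic elliptic orbit. Markus and Meyer \cite{MM} used this argument near an extremum of the Hamiltonian, but nothing forces ellipticity on a level chosen in advance. In the $C^1$ topology on symplectic maps, elliptic orbits can be created whenever partial hyperbolicity fails \cite{N,SX}. The perturbations involved, like their analogues for potentials \cite{LRR}, are supported in very thin neighborhoods of long orbits, and they are not small in the smooth topology. The answer can also be negative: one particle on a closed manifold of negative curvature remains ergodic when any small potential is added \cite{An}.

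The systems that matter for the ergodic hypothesis have several particles. Hard balls on a torus are ergodic, see \cite{Si}. For smooth interactions, Donnay \cite{Don} obtained elliptic islands for two particles on a flat torus by using grazing collisions, a mechanism also found in \cite{TR}. Rom-Kedar and Turaev \cite{RT} proved non-ergodicity at high energy for any number of particles, starting from an elliptic or parabolic orbit of the one-particle system. They point out that the grazing mechanism had not been made to work for more than two particles. In these results on gases the free motion is not hyperbolic. The case most favorable to ergodicity is the opposite one, where each free particle is Anosov. This is the model of Dolgopyat and Liverani \cite{DL}, who remark that elliptic islands could occur when a particle is slow, and that a direct study of this regime seems extremely hard.

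We prove that these islands exist, for a $C^\infty$ open and dense set of short range interactions. The difficulty is that, when the interaction is weak, some particle is fast at every time, and a weak force has almost no effect on the instability of a fast particle. Our orbit lets two particles hand over all the energy to each other through many grazing encounters. While a particle is almost at rest, a very small potential is enough to rotate its linearized flow by an arbitrary amount, and this cancels the expansion that it has accumulated during the rest of the period.

Several ingredients are borrowed. A long closed orbit which crosses the support of a perturbation only once makes a smooth small perturbation act like a large one. This idea is due to Herman, see \cite{MS}. Changing the energy along homoclinic excursions is Mather's mechanism, see \cite{BT}. Cancelling hyperbolicity by a rotation is the principle of the $C^1$ results quoted above. Controlling the linearized flow by the Hessian of the potential comes from \cite{Co,RR}, and controlling higher jets from \cite{KT}.

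\section{Introduction}

Let $M$ be a closed connected smooth ($C^\infty$) Riemannian manifold of dimension $d+1\geq 2$, and let $\mG$ be a connected graph with vertices $1,\dots,N$, where $N\geq2$. An \emph{interaction} is a smooth function $W$ on $M\times M$ such that $W(x,y)=W(y,x)$. It defines on $T^*M^N$ the Hamiltonian
$$
H_W(q,p)=\frac12\sum_{i=1}^N|p_i|^2+\sum_{\{i,j\}\in\mG}W(q_i,q_j).
$$
The complete graph describes a gas of identical particles, and a portion of a lattice gives the model of \cite{DL}.

\begin{defn}
A closed orbit is a \emph{twist orbit} if its return map, restricted to the energy level, has the following properties:
\begin{enumerate}
\item All the multipliers have modulus one. Writing them $e^{\pm i\omega_l}$, we have $\sum m_l\omega_l\notin2\pi\Zm$ for each integer vector $m$ with $0<\sum|m_l|\leq4$.
\item The torsion matrix of the Birkhoff normal form, which is the derivative of the rotation angles with respect to the actions, is invertible.
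\end{enumerate}
\end{defn}

Twist orbits persist under $C^\infty$-small changes of the Hamiltonian and under small changes of the energy. By the KAM theorem \cite{Po}, each neighborhood of a twist orbit in its energy level contains a union of quasi-periodic invariant tori which has positive Liouville measure. In particular the flow is not ergodic on the component of the level which contains this orbit.

Let $\mW_\rho$ be the Fr\'echet space of interactions which vanish when $\dist(x,y)\geq\rho$, and let $v(\rho)$ be the largest volume of a ball of radius $\rho$ in $M$. The main result is the following.

\begin{thm}\label{thm-gas}
Assume that $M$ has negative curvature, that it is orientable if it is a surface, and that $\mG$ is complete. There exists $\rho_0>0$, depending only on $M$, such that the following holds whenever
$$
0<\rho<\rho_0,\qquad N\,v(\rho)\leq\tfrac12\vol(M),\qquad E>0.
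$$

For an open and dense set of $W\in\mW_\rho$, the level $\{H_W=E\}$ contains a twist orbit. In particular it is not ergodic.
\end{thm}

There is no condition on the size or on the sign of $W$. We can also allow interactions of arbitrary range, provided that they are flat along one closed geodesic.

\begin{thm}\label{thm-flat}
Let $M$, $N$, $\mG$ and $E>0$ be arbitrary. Let $\gamma\subset M$ be a hyperbolic closed geodesic with a transverse homoclinic orbit, for example any closed geodesic if the curvature is negative. Let $\mW_\gamma$ be the space of interactions which vanish with all their derivatives on $\gamma\times M$.

For an open and dense set of $W\in\mW_\gamma$, the level $\{H_W=E\}$ contains a twist orbit.
\end{thm}

In both theorems the period of the orbit can be required to exceed any given number. Taking countable intersections, we see that a generic $W$ has infinitely many twist orbits of energy $E$, and that it is non-ergodic for an open and dense set of positive energies. Since $0\in\mW_\gamma$, we also obtain the following, where the last sentence comes from the Maupertuis principle.

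\begin{cor}
Let $M$ have negative curvature. For each $\mG$ and $E>0$, there is a $C^\infty$-open set of interactions, accumulating on $0$, for which the level $\{H_W=E\}$ is not ergodic. For each $N\geq2$, the product metric of $M^N$ is a $C^\infty$ limit of conformal metrics which have a twist closed geodesic.
\end{cor}

Two questions are not settled here. We do not prove that twist orbits exist for a dense set in a whole neighborhood of $0$ in the space of all interactions. We also do not treat genericity among interactions which depend only on $\dist(x,y)$.

Both theorems are deduced from one perturbation result. We call \emph{homoclinic geodesic} a non-closed geodesic $h:\Rm\to M$, of unit speed, whose velocity is a transverse homoclinic orbit of a hyperbolic closed geodesic $\gamma$. The closure of its image is $K=h(\Rm)\cup\gamma$, a compact set of volume zero. If $\Omega\subset M\times M$ is open and symmetric, we write $\mW_c(\Omega)$ for the space of interactions with compact support in $\Omega$.

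\begin{defn}\label{def-adm}
Let $F\subset\Omega$ be compact and symmetric. The pair $(F,\Omega)$ is \emph{admissible} if, the vertices being numbered so that $\{1,2\}\in\mG$, there exist homoclinic geodesics $h_1,h_2$ with different images, with limits $\gamma_1,\gamma_2$ and closures $K_1,K_2$, and distinct points $z_3,\dots,z_N$ outside $K_1\cup K_2$, such that, setting $K_j=\{z_j\}$ for $j\geq3$:
\begin{enumerate}
\item $h_1(\Rm)\times h_2(\Rm)$ meets $\Omega$, while $\gamma_1\times K_2$ and $K_1\times\gamma_2$ are disjoint from $F$.
\item If $j\geq3$, then $K_i\times K_j$ is disjoint from $F$ for every $i\neq j$, and it meets $\Omega$ for some neighbor $i$ of $j$ in $\mG$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm-pert}
If $(F,\Omega)$ is admissible, then there exist interactions $u\in\mW_c(\Omega)$, arbitrarily small in the $C^\infty$ topology, such that $H_u$ has a twist orbit of energy $1/2$ and of arbitrarily large minimal period, along which $(q_i,q_j)\notin F$ for all $i\neq j$.
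\end{thm}

Theorems \ref{thm-gas} and \ref{thm-flat} are reduced to Theorem \ref{thm-pert} in Section \ref{sec-hom}. Along our orbit, the particles $3,\dots,N$ rest at the points $z_j$, and the first two move on very long closed geodesics. Their motion is then that of one point on a large flat torus, described in Section \ref{sec-torus}. Section \ref{sec-shear} contains the linear algebra. We build the orbit in Section \ref{sec-graz}, make it elliptic in Section \ref{sec-ret}, and obtain the torsion condition in Section \ref{sec-tor}.

\section{Homoclinic geodesics}\label{sec-hom}

This section derives Theorems \ref{thm-gas} and \ref{thm-flat} from Theorem \ref{thm-pert}. Let $g^t$ be the geodesic flow on the unit tangent bundle. We use two standard properties of a compact hyperbolic invariant set, see \cite{FH}. There are constants $C,\lambda>0$ such that, for $v,v'$ in this set and $\delta$ small:

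\begin{itemize}
\item[(G)] \emph{Gluing.} If $\dist(v,v')\leq\delta$, there are a vector $w$ and a time $|\tau|\leq C\delta$ such that $\dist(g^{-t}w,g^{-t}v)$ and $\dist(g^{t+\tau}w,g^tv')$ are at most $C\delta e^{-\lambda t}$ for $t\geq0$.
\item[(C)] \emph{Closing.} If $\dist(v,g^Tv)\leq\delta$ with $T$ large, there is a periodic vector $w$, with a period within $C\delta$ of $T$, such that $\dist(g^tw,g^tv)\leq C\delta e^{-\lambda\min(t,T-t)}$ on $[0,T]$.
\end{itemize}

These properties apply to the closure of a transverse homoclinic orbit. In negative curvature they apply to the whole unit tangent bundle, and all homoclinic orbits are transverse. A \emph{connection} from an oriented closed geodesic $\alpha$ to another one $\beta$ is a geodesic whose velocity is asymptotic to $\alpha$ in the past and to $\beta$ in the future.

\begin{lem}\label{lem-three}
Let $M$ be as in Theorem \ref{thm-gas}. There exist disjoint closed geodesics $\gamma_0,\gamma_1,\gamma_2$ and, for $i=1,2$, connections from $\gamma_i$ to $\gamma_0$ and from $\gamma_0$ to $\gamma_i$ which do not meet $\gamma_{3-i}$.
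\end{lem}

\begin{proof}
An orientable surface of negative curvature contains an embedded pair of pants bounded by three disjoint simple closed geodesics. A lift of this pair of pants to the universal cover is convex. So it contains the geodesic joining an end of one boundary line to an end of another one, and this geodesic cannot touch the boundary. This gives the connections.

In dimension at least three we use Lemma \ref{lem-avoid} of the Appendix. We choose any $\gamma_1$, then $\gamma_2$ disjoint from $\gamma_1$, then $\gamma_0$ disjoint from both. The same lemma provides the connections.
\end{proof}

\begin{prop}\label{prop-adm}
Under the hypotheses of Theorem \ref{thm-gas}, with $\rho_0$ small enough, the pair $(F,\Omega)$ is admissible for $\Omega=\{\dist<\rho\}$ and every compact symmetric $F\subset\Omega$. The same holds under the hypotheses of Theorem \ref{thm-flat} for $\Omega=(M-\gamma)^2$.
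\end{prop}

\begin{proof}
In the first case, let $X_i$ be the union of $\gamma_i$, of $\gamma_0$ and of the two connections between them given by Lemma \ref{lem-three}. It is compact, has volume zero, and is disjoint from $\gamma_{3-i}$. Take $\rho_0$ smaller than the injectivity radius, such that $\dist(X_i,\gamma_{3-i})>2\rho_0$, and such that the $2\rho_0$-neighborhood of $X_1\cup X_2$ has volume at most $\vol(M)/2$.

Let $\rho<\rho_0$. Gluing the two connections of $X_i$ at vectors very close to $\dot\gamma_0(0)$, we get a geodesic $h_i$, homoclinic to $\gamma_i$, which stays within $\rho/3$ of $X_i$ and passes within $\rho/3$ of $\gamma_0(0)$. The first condition of Definition \ref{def-adm} follows.

Choose $\rho'<\rho$ such that $F\subset\{\dist<\rho'\}$. Suppose that $K_1,\dots,K_{j-1}$ are defined, with $3\leq j\leq N$. The closed $\rho'$-neighborhood of their union has volume at most $\vol(M)/2+(j-3)v(\rho)<\vol(M)$. Since $M$ is connected, there is a point $z_j$ at distance exactly $\rho'$ from this union. These points satisfy the second condition.

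In the second case, $\gamma$ has infinitely many transverse homoclinic orbits by the Birkhoff--Smale theorem, and we take two of them with different images. There is a neighborhood $U$ of $\gamma$ such that $F$ is disjoint from $U\times M$ and from $M\times U$. It is enough to take the $z_j$ in $U-(K_1\cup K_2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-gas} and \ref{thm-flat}]
Only density has to be proved. With $\Omega$ as in Proposition \ref{prop-adm}, the space $\mW_\rho$, respectively $\mW_\gamma$, consists of the interactions which are flat on the complement of $\Omega$. So $\mW_c(\Omega)$ is dense in it \cite[Chapter I]{Ma}. Let $W\in\mW_c(\Omega)$, and let $u$ be given by Theorem \ref{thm-pert} for $F=\supp W$. After rescaling time, $H_{2Eu}$ has a twist orbit of energy $E$. In a neighborhood of this orbit, $H_{W+2Eu}=H_{2Eu}$.
\end{proof}

\section{The flat torus}\label{sec-torus}

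We start the proof of Theorem \ref{thm-pert}, and fix the data of Definition \ref{def-adm} until the Appendix.

Since $h_i$ is homoclinic, $\dist(\dot h_i(-T/2),\dot h_i(T/2))$ tends to $0$ when $T\to\infty$ along a suitable arithmetic progression. By (C), there is a sequence of pairs of closed unit speed geodesics $\Gamma_1,\Gamma_2$, of periods $\ell_1,\ell_2$, such that
\begin{equation}\label{eq-shadow}
L:=\ell_1\to\infty,\qquad \ell_2=L+O(1),\qquad \sup_{|s|\leq\ell_i/2}\dist(\dot\Gamma_i(s),\dot h_i(s))\to0 .
\end{equation}
We omit the index of the sequence and write $L\to\infty$. The map
$$
s=(s_1,s_2)\longmapsto(\Gamma_1(s_1),\Gamma_2(s_2),z_3,\dots,z_N)
$$
is a totally geodesic isometric immersion into $M^N$ of the flat torus $\Tm=\Rm^2/(\ell_1\Zm\times\ell_2\Zm)$. For large $L$ we regard a fixed bounded subset of $\Rm^2$ as a subset of $\Tm$.

Near this torus we use coordinates $(s,\xi_1,\xi_2,\zeta_3,\dots,\zeta_N)$. Here $\zeta_j\in\Rm^{d+1}$ are normal coordinates at $z_j$, and $(s_i,\xi_i)\in\Rm\times\Rm^d$ are Fermi coordinates along $\Gamma_i$, defined by parallel normal frames which converge to frames along $h_i$. After one period, $\xi_i$ is changed by an orthogonal matrix.

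We say that a number $s$ is \emph{simple} for $h_i$ if $h_i(s)$ does not belong to $\gamma_i$, to $K_{3-i}$, or to $h_i(\Rm-\{s\})$. The other numbers form a countable set, because distinct geodesic branches are nowhere tangent. This set is also closed, because $h_i$ is an immersion whose two ends converge to $\gamma_i$. We set
$$
\tilde O=(h_1\times h_2)^{-1}(\Omega),\qquad Z=(h_1\times h_2)^{-1}(F),
$$
and we let $O$ be the set of points of $\tilde O$ both of whose coordinates are simple. Then $O$ is open and dense in $\tilde O$. By admissibility, $\tilde O$ is not empty and $Z$ is a compact subset of it. We think of $Z$ as an obstacle to be avoided, and of $O$ as the region where we may put a potential.

\begin{lem}\label{lem-ext}
Let $D\subset O$ be compact, and let $L$ be large. To each smooth function $f(s,\xi_1,\xi_2)$ vanishing for $s\notin D$ one can associate $u\in\mW_c(\Omega)$ such that $\sum_{\mG}u(q_i,q_j)=f$ near the torus, and
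$$
\|u\|_{C^r}\leq C(r,D)\,\|f\|_{C^r(\{|\xi_i|\leq1\})}
$$
for each $r$, with constants independent of $L$.
\end{lem}

\begin{proof}
Let $I_i$ be a finite union of compact intervals of simple numbers whose interior contains the $i$-th projection of $D$. By \eqref{eq-shadow}, there is $r_0\in\,]0,1[$ such that the following holds for all large $L$. The Fermi coordinates embed $I_i\times\{|\xi_i|\leq r_0\}$ onto a set $U_i\subset M$, with uniform bounds on all derivatives. The set $U_i$ meets neither $\Gamma_{3-i}$ nor the points $z_j$, and it contains $\Gamma_i(s)$ only for $s\in I_i$ modulo $\ell_i$. Finally, the points of $U_1\times U_2$ with $s\in D$ belong to $\Omega$.

Multiplying $f$ by a fixed cutoff in $(\xi_1,\xi_2)$, we get a smooth function $\tilde u$ supported in $U_1\times U_2$. We set $u(x,y)=\tilde u(x,y)+\tilde u(y,x)$. Near the torus, the only term of the sum which can be non-zero is $\tilde u(q_1,q_2)$.
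\end{proof}

Let us consider a total potential which, near the torus, has the form
\begin{equation}\label{eq-pot}
V(s)+\tfrac12\langle B_1(s)\xi_1,\xi_1\rangle+\tfrac12\langle B_2(s)\xi_2,\xi_2\rangle .
\end{equation}
Up to terms of order three in the variables $\xi,\dot\xi,\zeta,\dot\zeta$, the Lagrangian is
$$
\tfrac12|\dot s|^2-V(s)+\tfrac12\sum_{i=1,2}\Big(|\dot\xi_i|^2-\big\langle(\dot s_i^2R_i(s_i)+B_i(s))\xi_i,\xi_i\big\rangle\Big)+\tfrac12\sum_{j\geq3}|\dot\zeta_j|^2,
$$
where $R_i$ is the Jacobi curvature operator along $\Gamma_i$. So each solution of $\ddot s=-\nabla V(s)$ on $\Tm$ is an orbit of the full system. The linearized system along it is the direct sum of the linearized system of the motion on $\Tm$, of the equations $\ddot\zeta_j=0$, and of
\begin{equation}\label{eq-xi}
\ddot\xi_i=-\big(\dot s_i^2R_i(s_i)+B_i(s)\big)\xi_i,\qquad i=1,2 .
\end{equation}

We need the first of these systems explicitly in one situation. Let $(\sigma,y)$ be arc length and signed distance along an arc of curvature $\kappa(\sigma)$ in $\Tm$, and suppose that $V=-\kappa(\sigma)y+\frac12b(\sigma)y^2$ near this arc. Then
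$$
\ddot y=-\kappa(1-\kappa y)\dot\sigma^2+\kappa-by ,
$$
and the arc, run at unit speed, is an orbit of energy $1/2$. On this energy level $\dot\sigma^2=1+4\kappa y$ to first order. The linearized flow, restricted to the level and taken modulo the vector field, is therefore given by
\begin{equation}\label{eq-y}
\ddot y=-(3\kappa^2+b)\,y .
\end{equation}

\section{Products of shears}\label{sec-shear}

We show here that a bounded number of bounded kicks, applied to a free particle, can make any symplectic matrix elliptic. Let $\Sym(d)$ be the space of symmetric $d\times d$ matrices, and let $\Un(d)\subset\Sp(2d)$ be the compact group of orthogonal symplectic matrices.

\begin{lem}\label{lem-rot}
For each $P\in\Sp(2d)$ and each $\omega_1,\dots,\omega_d\in\,]0,\pi[$, there exists $G\in\Un(d)$ such that the eigenvalues of $PG$ are $e^{\pm i\omega_l}$.
\end{lem}

\begin{proof}
Write the Cartan decomposition $P=G_1DG_2$, where $G_i\in\Un(d)$ and $D$ acts on the $l$-th symplectic coordinate plane by $\mathrm{diag}(\mu_l,1/\mu_l)$ with $\mu_l>0$. Let $G_0$ act on this plane by the rotation of angle $\phi_l$, and set $G=G_2^{-1}G_0G_1^{-1}$. Then $PG$ is conjugate to $DG_0$, whose $l$-th block has trace $(\mu_l+1/\mu_l)\cos\phi_l$. We choose $\phi_l$ so that this trace is $2\cos\omega_l$.
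\end{proof}

For $A\in\Sym(d)$ we set
$$
S(A)=\begin{bmatrix}I&0\\-A&I\end{bmatrix},\qquad T(A)=\begin{bmatrix}I&I\\0&I\end{bmatrix}S(A),
$$
so that $T(A)$ describes a kick followed by a free flight of duration one. We define $\Pi_J(A_1,\dots,A_J)=T(A_J)\cdots T(A_1)$.

\begin{prop}\label{prop-shear}
For each large multiple $J$ of $4$, there exist a compact set $\mA\subset\Sym(d)^J$ and $\eta>0$ such that every continuous map $\mA\to\Sp(2d)$ which is uniformly $\eta$-close to $\Pi_J$ contains $\Un(d)$ in its image.
\end{prop}

\begin{proof}
The matrix $T_0=T(2I)$ satisfies $T_0^2=-I$, and $T(2I+A)=T_0S(A)$. Hence
$$
S(A)=T_0^3\,T(2I+A)\qquad\text{and}\qquad T_0S(A)T_0^{-1}=T(2I+A)\,T_0^3
$$
are values of $\Pi_4$. These two families are the groups of symplectic maps which fix pointwise the Lagrangian spaces $\{0\}\times\Rm^d$ and $T_0(\{0\}\times\Rm^d)$. The two spaces are transverse, so the two groups generate $\Sp(2d)$. Thus $\Sp(2d)$ is the union of the images of the maps $\Pi_{4k}$, and one of these maps has a regular point by Sard's theorem.

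Appending a suitable word to this regular point, we see that each $G\in\Sp(2d)$ is the value of some $\Pi_{4k}$ at a regular point. This map sends a small embedded closed ball diffeomorphically onto a neighborhood of $G$. By degree theory, all continuous maps close enough to it on this ball cover a fixed smaller neighborhood of $G$. We cover $\Un(d)$ by finitely many of these smaller neighborhoods. We then give the same length $J$ to the corresponding words by appending factors $T_0^4=I$.
\end{proof}

From now on we fix a value of $J$ which is suitable both in dimension $d$ and in dimension $1$, together with the corresponding compact sets and a common $\eta$.

\section{Grazing orbits}\label{sec-graz}

We construct a closed orbit on $\Tm$ which avoids the obstacle $Z$ and whose velocity makes a full turn. If $Z$ is empty, we replace it by one point of $\tilde O$. We write $e(\theta)=(\cos\theta,\sin\theta)$ and $\nu(\theta)=e(\theta+\pi/2)$. Since $\tilde O$ is open and $O$ is dense in it, we have the following property.

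\begin{itemize}
\item[$(*)$] For each non-empty compact set $Y\subset\tilde O$ and each $\theta$, there is $s\in O$ such that $\langle s,\nu(\theta)\rangle>\max_Y\langle\cdot,\nu(\theta)\rangle$.
\end{itemize}

\begin{lem}\label{lem-scat}
There exists a smooth function $w\geq0$, compactly supported in $O$, with the following property. For each small $\epsilon>0$ there is $\alpha\in\,]0,1[$ such that, for all $\theta\in\Rm$ and $\beta\in\,]0,\alpha]$, the equation $\ddot s=-\epsilon\nabla w(s)$ has a solution in $\Rm^2-Z$ with velocity $e(\theta)$ near $t=-\infty$ and $e(\theta+\beta)$ near $t=+\infty$.
\end{lem}

\begin{proof}
Let $m(\theta)=\max_Z\langle\cdot,\nu(\theta)\rangle$. By $(*)$ and compactness of the circle, there exist $\delta>0$ and $w\geq0$, compactly supported in $O$, such that for each $\theta$ the function $w$ is positive somewhere in $\{\langle\cdot,\nu(\theta)\rangle\geq m(\theta)+\delta\}$. Let $r_1$ be such that $Z\cup\supp w\subset\{|s|<r_1\}$, and set
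$$
\hat w(\theta,b)=\int_\Rm w\big(b\nu(\theta)+te(\theta)\big)\,dt,\qquad m(\theta)+\delta\leq b\leq r_1 .
$$
The maximum of $\hat w(\theta,\cdot)$ is bounded below by a positive constant, and $\hat w(\theta,r_1)=0$. So there are $c>0$ and, for each $\theta$, a value $b(\theta)$ at which $-\partial_b\hat w\geq c$.

Consider the solution which comes in along the line $b\nu(\theta)+te(\theta)$. It stays $O(\epsilon)$-close to this line while crossing the disc of radius $r_1$, and never returns to the disc. Hence it avoids $Z$ for small $\epsilon$. Its angle of deflection is continuous in $b$ and equals $-\epsilon\,\partial_b\hat w(\theta,b)+O(\epsilon^2)$, uniformly. This angle is $0$ at $b=r_1$ and at least $\alpha:=c\epsilon/2$ at $b(\theta)$, so it takes all the intermediate values.
\end{proof}

We fix $w$, then $\epsilon$ as small as we wish, and a small number $\Delta>0$. The condition on $\Delta$, given in Section \ref{sec-ret}, involves only the constants of Section \ref{sec-shear} and the curvature of $M$. We now choose finitely many trajectories in the plane. They do not depend on $L$.

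Subdivide $[0,2\pi]$ into intervals of length at most $\alpha$, in such a way that $\pi/2$ is a subdivision point and that $e(\theta)$ has a rational direction at each subdivision point $\theta$. For each interval $[\theta,\theta']$, take a solution given by Lemma \ref{lem-scat} which turns $e(\theta)$ into $e(\theta')$.

By $(*)$ applied to $Z\cup\supp w$, there are also $J+1$ distinct lines of direction $e(0)$, within distance $\Delta$ of each other, which meet $O$ and avoid $Z\cup\supp w$. We call them the \emph{horizontal lines}. We choose in the same way $J+1$ \emph{vertical lines} of direction $e(\pi/2)$. Inserting these lines at the angles $0$ and $\pi/2$, we get a cyclic list $c_1,\dots,c_n$ of solutions of $\ddot s=-\epsilon\nabla w$. They have energy $1/2$, they avoid $Z$, and the outgoing velocity of $c_k$ is the incoming velocity of $c_{k+1}$.

No member of the list is a time shift of another one, or the time reversal of any member. Indeed, the lines are distinct, and the other members have different incoming velocities and all turn in the positive direction. As they have the same energy, uniqueness of solutions implies that all their crossings and self-crossings are transverse. These are therefore finite in number in each bounded set.

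A deflected solution enters $\supp w$ for the first time, and leaves it for the last time, at points of the open set $O$. So each $c_k$ contains two points $a_k^-,a_k^+$ of $O-\supp w$, in this order, which are not crossing points, and such that $c_k$ avoids $\supp w$ before $a_k^-$ and after $a_k^+$. On each horizontal or vertical line we choose a third point $a_k^0\in O$ between these two, which is not a crossing point. We surround all these points by small disjoint closed discs $D_k^\pm$ and $D_k^0$, contained in $O-(Z\cup\supp w)$, each of which meets the union of the $c_k$ in just one diameter.

\begin{prop}\label{prop-orbit}
For large $L$, there exist a function $f$ supported in the discs $D_k^\pm$, with $\|f\|_{C^r}=O(1/L)$ for each $r$, and a closed orbit $c$ of energy $1/2$ of the potential $\epsilon w+f$ on $\Tm$, such that:
\begin{enumerate}
\item The orbit $c$ crosses each of the discs exactly once per period, and it crosses $D_k^0$ along $c_k$. Each of the coordinates $s_1,s_2$ takes all its possible values.
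\item Along $c$, we have $(q_i,q_j)\notin F$ for all $i\neq j$.
\item Between the points $a_k^0$ of two consecutive horizontal lines, the orbit spends a time $L+O(1)$ and avoids $\supp w$. There, it is straight with $|\dot s_2|\leq2\Delta/L$, except during a time $O(1)$ when $\dot s_2$ and the curvature $\kappa$ are $O(1/L)$. Near this arc $f=-\kappa y$. The same holds for the vertical lines, with $\dot s_1$ in place of $\dot s_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(m_1,m_2)$ be the primitive integer vector which is positively proportional to the outgoing velocity of $c_k$, and set $\lambda_k=(m_1\ell_1,m_2\ell_2)$. We join $a_k^+$ to $a_{k+1}^-+\lambda_k$ by a segment. By \eqref{eq-shadow}, its direction differs from this velocity by $O(1/L)$.

Let $Y\subset\Rm^2$ be any fixed disc. Since $(m_1,m_2)$ is primitive, for large $L$ the segment meets no translate of $Y$ by the lattice other than $Y$ and $Y+\lambda_k$. In these two discs it converges to the part of $c_k$ after $a_k^+$, and to the translate of the part of $c_{k+1}$ before $a_{k+1}^-$. Consequently its projection to $\Tm$ stays at a distance bounded below from $Z$, from $\supp w$, and from all our discs, apart from its initial piece in $D_k^+$ and its final piece in $D_{k+1}^-$.

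These segments and the arcs of $c_k$ from $a_k^-$ to $a_k^+$ form a closed curve in $\Tm$, with corners of angle $O(1/L)$ at the points $a_k^\pm$. We round each corner, by means of a fixed cutoff, in the inner half of $D_k^\pm$. The resulting curve $c$ is, in this disc, the graph over the diameter of a function which is $O(1/L)$ in each $C^r$ norm. In the coordinates $(\sigma,y)$ along $c$ we set $f=-\kappa(\sigma)y\,\psi(y)$ in these discs, where $\psi$ is a fixed cutoff with small support, equal to $1$ near $0$. By the end of Section \ref{sec-torus}, $c$ is an orbit of energy $1/2$. The first and third assertions follow from the construction.

There is $\delta>0$, independent of $L$, such that $c$ stays at distance at least $\delta$ from $Z$. By the first admissibility condition, the image of $\{\dist(\cdot,Z)\geq\delta\}$ under $h_1\times h_2$ has a closure disjoint from $F$. Together with \eqref{eq-shadow}, this gives the second assertion for the pair $\{1,2\}$. For the other pairs it follows from \eqref{eq-shadow} and the second admissibility condition.
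\end{proof}

\section{The return map}\label{sec-ret}

We now make the orbit $c$ elliptic without moving it.

Number the horizontal lines $1,\dots,J+1$ in the order in which they are visited. In the disc $D_k^0$ of the $k$-th one, for $k\leq J$, we add to the potential the term
\begin{equation}\label{eq-kick}
\frac1{2L}\,\chi(\sigma)\psi(y)\big(b_k\,y^2+\langle A_k\xi_2,\xi_2\rangle\big).
\end{equation}
Here $\sigma$ is measured from $a_k^0$, and $\chi\geq0$ is a fixed bump function of integral one with small support. The parameters $(b_1,\dots,b_J)$ and $(A_1,\dots,A_J)$ range over the compact sets of Proposition \ref{prop-shear}. On the first $J$ vertical lines we add in the same way the terms $\frac1{2L}\chi(\sigma)\psi(y)\langle A'_k\xi_1,\xi_1\rangle$.

The total potential has the form \eqref{eq-pot}, and $c$ is still an orbit. The linearized return map of the first two particles is a direct sum $P_0\oplus P_1\oplus P_2$, where $P_0\in\Sp(2)$ comes from the motion on $\Tm$ and $P_i\in\Sp(2d)$ from the variable $\xi_i$. The block $P_0$ depends only on the parameters $b_k$, the block $P_1$ only on the $A'_k$, and the block $P_2$ only on the $A_k$.

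\begin{prop}\label{prop-ell}
If $\Delta$ is small enough and $L$ is large enough, then for any $\omega_1,\dots,\omega_{2d+1}\in\,]0,\pi[$ the parameters can be chosen so that the eigenvalues of $P_0\oplus P_1\oplus P_2$ are $e^{\pm i\omega_l}$.
\end{prop}

\begin{proof}
We start with $P_2$. Consider the part of the orbit which begins on entering the disc $D^0_1$ of the first horizontal line and ends on entering the disc $D^0_{J+1}$ of the last one. Let $\Pi(A)$ be the transition matrix of \eqref{eq-xi} along this part, in the variables $(\xi_2,L\dot\xi_2)$. It is symplectic and continuous in $A=(A_1,\dots,A_J)$. The block $P_2$ is conjugate to $P\,\Pi(A)$, where $P\in\Sp(2d)$ accounts for the remainder of the period and for the holonomy of the frame. We know nothing about $P$, except that it does not depend on $A$.

In the time $\tau=t/L$, equation \eqref{eq-xi} on this part of the orbit reads
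$$
\frac{d^2\xi_2}{d\tau^2}=-\Big(L^2\dot s_2^2R_2(s_2)+\sum_{k=1}^JL\chi\big(L(\tau-\tau_k)\big)A_k\Big)\xi_2 ,
$$
where $\tau_k$ is the time of passage at $a_k^0$. By Proposition \ref{prop-orbit} we have $\tau_{k+1}-\tau_k=1+O(1/L)$. The $k$-th term of the sum has integral $A_k$ and is supported in an interval of length $O(1/L)$. The first term has a norm in $L^1(d\tau)$ at most $4J\Delta^2\sup\|R_2\|+O(1/L)$. By Gronwall's inequality,
$$
\|\Pi(A)-\Pi_J(A)\|\leq C\Delta^2+O(1/L)
$$
uniformly on $\mA$ for $\Delta\leq1$, where $C$ depends only on $J$, on $\mA$ and on the curvature of $M$. We require $C\Delta^2<\eta/2$. For large $L$, Proposition \ref{prop-shear} shows that $\Pi(\mA)$ contains $\Un(d)$, and Lemma \ref{lem-rot} gives the prescribed eigenvalues.

The block $P_1$ is treated in the same way on the vertical lines. For $P_0$ we use the horizontal lines and equation \eqref{eq-y}. The first term is then $3L^2\kappa^2$, whose norm in $L^1(d\tau)$ is $O(1/L)$, and the argument applies with $d=1$.
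\end{proof}

Let us check that the interaction is small. We apply Lemma \ref{lem-ext} twice. The function $\epsilon w$, with $D=\supp w$, gives an interaction of $C^r$ norm at most $C_r\epsilon$, where $C_r$ is independent of $\epsilon$ and $L$. The other terms are supported in the discs, which depend on $\epsilon$ but not on $L$. They give an interaction of $C^r$ norm $O(1/L)$, uniformly in the parameters. So the sum belongs to any given neighborhood of $0$ if we take $\epsilon$ small and then $L$ large. The minimal period of $c$ is at least $L$.

We fix such an $L$, and parameters for which $2\pi,\omega_1,\dots,\omega_{2d+1}$ are rationally independent. Let $T$ be the period of $c$. The remaining perturbations can be taken arbitrarily small with $L$ fixed.

It remains to confine the resting particles. For $j\geq3$, admissibility provides a neighbor $i$ of $j$ and a point $x_j\in K_i$ with $(x_j,z_j)\in\Omega$. Let $\chi_j\geq0$ and $\psi_j$ be cutoff functions on $M$, equal to $1$ near $x_j$ and near $z_j$ respectively. We choose them, independently of $L$, so that $\supp\chi_j\times\supp\psi_j\subset\Omega$ and so that $\supp\psi_j$ avoids all the $K_l$ with $l\neq j$. Given a polynomial $Q_j$ in the coordinates $\zeta_j$, we add the interaction
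\begin{equation}\label{eq-rest}
\chi_j(x)\,(\psi_jQ_j)(x')+\chi_j(x')\,(\psi_jQ_j)(x),\qquad (x,x')\in M\times M .
\end{equation}
Near the orbit, it changes the total potential by $Q_j(\zeta_j)\sum_l\chi_j(q_l)$, where the sum is over the neighbors $l$ of $j$. Let $\mu_j(t)\geq0$ be the value of this sum along the orbit. It is not identically zero. Indeed, either the particle $i$ rests at $x_j$, or it runs over the whole of $\Gamma_i$, which passes near $x_j$ since $L$ is large.

We take $Q_j=\frac12\sum_m\delta_{jm}\zeta_{jm}^2$ with small $\delta_{jm}>0$. This changes neither the orbit nor the blocks $P_0,P_1,P_2$. The other linearized equations become
$$
\ddot\zeta_{jm}=-\delta_{jm}\,\mu_j(t)\,\zeta_{jm}.
$$
The monodromy of this equation has trace $2-\delta_{jm}T\int_0^T\mu_j+O(\delta_{jm}^2)$. So it is elliptic, with an angle which varies with $\delta_{jm}$. We choose the $\delta_{jm}$ so that $2\pi$ and all the $N(d+1)-1$ rotation angles of the orbit are rationally independent. The first condition in the definition of twist orbits now holds.

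\section{The torsion}\label{sec-tor}

The next proposition ends the proof of Theorem \ref{thm-pert}. Let $u$ be the interaction constructed so far.

\begin{prop}
There exists $u_4\in\mW_c(\Omega)$ such that $c$ is a twist orbit of $H_{u+\lambda u_4}$ for all but finitely many $\lambda\in\Rm$.
\end{prop}

\begin{proof}
Take a coordinate along the orbit as the time variable. The flow on the energy level is then generated, near the orbit, by a $T$-periodic Hamiltonian in the transverse variables. Suppose that the total potential defined by $u_4$ vanishes to order four on the orbit, with quartic part $q_t$. Adding $\lambda u_4$ changes the periodic Hamiltonian by $\lambda q_t$ and by terms of higher order.

Let $(I,\phi)$ be action-angle coordinates of the linearized return map, and let $\Phi_t$ be the linearized flow. Quartic terms enter the Birkhoff normal form of order four through their average. So the multipliers are unchanged, and the torsion matrix is $\Theta+\lambda\Theta'$, where $\Theta$ is the torsion for $\lambda=0$ and $\Theta'$ is, up to a sign convention, the Hessian of
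$$
I\longmapsto\int_0^T\big\langle q_t\circ\Phi_t\big\rangle_\phi\,dt .
$$
Here $\langle\cdot\rangle_\phi$ is the mean over the angles. It is enough to make $\Theta'$ invertible, for then $\det(\Theta+\lambda\Theta')$ is a non-zero polynomial.

A linear form in $k$ pairs of variables can be written $\Lambda=\sum_{l=1}^k\alpha_l\sqrt{2I_l}\cos(\phi_l-\phi_l^0)$, and then
\begin{equation}\label{eq-four}
\langle\Lambda^4\rangle_\phi=3\Big(\sum_l\alpha_l^2I_l\Big)^2-\frac32\sum_l\alpha_l^4I_l^2 .
\end{equation}
In the variables $\alpha_l^2I_l$, the eigenvalues of this quadratic form belong to $\{-3/2,\,3k-3/2\}$. So it is non-degenerate when no $\alpha_l$ is zero.

Consider the time at which the orbit passes through $a_1^0$. For $i=1,2$, each of the $d$ eigenplanes of $P_i$ at this time is symplectic, hence not contained in the Lagrangian space $\{\xi_i=0\}$. So there is a linear form $\Lambda_i(\xi_i)$ which vanishes identically on none of them. We let $u_4$ be the sum of the interaction associated by Lemma \ref{lem-ext} to
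$$
\tilde\chi(\sigma)\psi(y)\big(y^4+\Lambda_1(\xi_1)^4+\Lambda_2(\xi_2)^4\big)
$$
and of the interactions \eqref{eq-rest} with $Q_j=\sum_m\zeta_{jm}^4$. Here $\tilde\chi\geq0$ has integral one and is concentrated near $a_1^0$.

The matrix $\Theta'$ is block diagonal. The blocks of $\xi_1$ and $\xi_2$ are invertible by \eqref{eq-four} when $\tilde\chi$ is concentrated enough. The blocks of $y$ and of the $\zeta_{jm}$ have size one. They are non-zero by \eqref{eq-four} with $k=1$, because $\tilde\chi$ and $\mu_j$ are non-negative and not identically zero.
\end{proof}

\appendix

\section{Geodesics avoiding a curve}

The following lemma was used in Section \ref{sec-hom}. Finer results on orbits of Anosov flows avoiding small sets can be found in \cite{Dol}. We only need two theorems of Anosov \cite{An}: in negative curvature the Liouville measure is ergodic, and the strong stable and unstable foliations are absolutely continuous.

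\begin{lem}\label{lem-avoid}
Assume that $M$ has negative curvature and dimension at least three, and let $X\subset M$ be a finite union of closed geodesics. Then some closed geodesic is disjoint from $X$. If $\alpha$ and $\beta$ are distinct closed geodesics disjoint from $X$, then some connection from $\alpha$ to $\beta$ is disjoint from $X$.
\end{lem}

\begin{proof}
For a unit vector $v$, let $r(v)$ be the distance from its base point to $X$. Set
$$
G_c=\big\{v:\ r(g^tv)\geq c/(1+t^2)\ \text{ for all }t\in\Rm\big\}.
$$
The set $\{r<2\delta\}$ has measure $O(\delta^2)$, and an orbit which enters $\{r<\delta\}$ stays in it for a time at least $\delta$. So the vectors whose orbit enters $\{r<\delta\}$ during a given unit interval of time have measure $O(\delta)$. Summing over these intervals, we see that the complement of $G_c$ has measure $O(c)$. Fix $c$ such that $G_c$ has positive measure.

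By Poincar\'e recurrence, there are $v\in G_c$ and large times $T$ such that $g^Tv$ belongs to $G_c$ and is arbitrarily close to $v$. On $[0,T]$ we have $r(g^tv)\geq c/(1+\min(t,T-t)^2)$. Hence the closed geodesic given by (C) avoids $X$.

Next, fix a point $v_*$ in the support of the restriction of the Liouville measure to $G_c$. Let $G'$ be the set of vectors $x\in\bigcup_{c'>0}G_{c'}$ for which there are times $T\to+\infty$ with $g^Tx\in G_c$ and $g^Tx\to v_*$. It has full measure by ergodicity. By absolute continuity, almost every point $y$ of the weak unstable manifold of $\alpha$ lies on the strong stable manifold of some $x\in G'$.

Moreover, the geodesic of almost every such $y$ avoids $X$. Indeed, in the universal cover the geodesics issued from the repelling end of a lift of $\alpha$ form a smooth foliation. Its space of leaves has dimension at least two, so the lifts of $X$ project to a null set in it.

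Fix $y$ with both properties. Since $\alpha$ avoids $X$, and since $\dist(g^ty,g^tx)$ decays exponentially as $t\to+\infty$, there is $c_1>0$ such that $y\in G_{c_1}$. Let $v=g^Ty$, where $T$ is one of the times above. For $T$ large and $0\leq t\leq T/2$, comparison with $g^Tx\in G_c$ gives $r(g^{-t}v)\geq c/(2+2t^2)$. For $t\geq T/2$ we have $|T-t|\leq t$, hence $r(g^{-t}v)\geq c_1/(1+t^2)$.

We have thus found $c_2>0$ and vectors $v$, arbitrarily close to $v_*$ and asymptotic to $\alpha$ in the past, such that $r(g^{-t}v)\geq c_2/(1+t^2)$ for all $t\geq0$. Reversing time and decreasing $c_2$, we find vectors $v'$, arbitrarily close to $v_*$ and asymptotic to $\beta$ in the future, such that $r(g^tv')\geq c_2/(1+t^2)$ for all $t\geq0$. When $v$ and $v'$ are close enough, the connection given by (G) avoids $X$.
\end{proof}

\end{document}
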